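\documentclass[notitlepage,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}
\title{Pitman's theorem for affine Weyl groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Brownian motion conditioned to stay in the alcove of an arbitrary affine Weyl group is obtained from an ordinary Brownian motion by iterated Pitman transforms and a time inversion. This was known for the interval. The information lost in the transformation is described by a measure on an infinite dimensional polytope, which plays for loop groups the role of the uniform measure on a Gelfand--Cetlin polytope.
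\end{abstract}

\section{Introduction}

Extending a result of Baryshnikov \cite{Bar}, Defosseux \cite{Def08} used Heckman's theorem \cite{Heckman} and branching rules to describe the minors of invariant random matrices of classical type by Lebesgue measure on Gelfand--Cetlin polytopes. For Brownian matrices this description has a pathwise form. It goes back to Pitman \cite{Pitman} in rank one, and to O'Connell and Yor \cite{OY} and Bougerol and Jeulin \cite{BJ} in higher rank. Biane, Bougerol and O'Connell \cite{BBO05,BBO09} extended it to all finite reflection groups. Finitely many Pitman transforms turn a Brownian motion into a Brownian motion conditioned to stay in the chamber, and the lost information is uniformly distributed on a string polytope.

The other irreducible Euclidean reflection groups are the affine Weyl groups. They have no longest element, so infinitely many transforms are needed. Bougerol and Defosseux \cite{BD} treated the interval, that is type $A_1^{(1)}$. They found that the iterated transforms do not converge, but that they do if the last one is replaced by a L\'evy transform. Defosseux and Herent \cite{DH} proved a converse. The proof in \cite{BD} uses an approximation by dihedral groups and an explicit law for the string data. Neither is available in higher rank, and to our knowledge no other affine type has been treated.

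In this paper we prove the theorem for every affine Weyl group. As in \cite{Def08}, we pass to the limit in a discrete representation theoretic model, here the random Littelmann paths of \cite{LLP,Def16}. The difficulty is that a part of the highest weight could be carried by string coordinates whose index tends to infinity, and so be invisible in the Brownian limit. We exclude this without computing the law of the string data. A closure property of strings (Lemma \ref{moves}) bounds an exponential moment of the possible loss at each wall, and the linear relation between the walls then forces every loss to vanish (Proposition \ref{key}).

\section{Brownian motion in an alcove}

Let $\Phi$ be an irreducible reduced root system spanning a Euclidean space $V$ of dimension $r$. We denote its simple roots by $\alpha_1,\dots,\alpha_r$ and its highest root by $\theta$, with $(\theta|\theta)=2$. We consider the associated untwisted affine Lie algebra \cite{Kac}, its Weyl group $W$, and its real weight space $\R\Lambda_0\oplus V\oplus\R\delta$. Here $\Lambda_0$ and $\delta$ are isotropic and orthogonal to $V$, and $(\Lambda_0|\delta)=1$. We write $\bar\lambda$ for the component of $\lambda$ in $V$, and we put
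\[
I=\{0,\dots,r\},\qquad \alpha_0=\delta-\theta,\qquad \alpha_i^\vee(\lambda)=2(\lambda|\alpha_i)/(\alpha_i|\alpha_i).
\]
We fix $\rho$ with $\alpha_i^\vee(\rho)=1$ for all $i\in I$. There are positive integers $a_i$ such that
\begin{equation}\label{level}
\sum_{i\in I}a_i\,\alpha_i^\vee(\lambda)=(\lambda|\delta).
\end{equation}
This number is the level of $\lambda$. Roots have level zero. The $\alpha_i^\vee(\lambda)$ determine $\lambda$ modulo $\delta$, and continuous processes will always be considered modulo $\delta$. For $z\in V$ we write $\hat z=\Lambda_0+z$. The alcove and the affine chamber are
\[
A=\{z\in V:\alpha_i^\vee(\hat z)>0\text{ for all }i\in I\},\qquad \mathcal C=\{t\hat z:t>0,\ z\in A\}.
\]
The group $W$ acts on $V$ as the group generated by the reflections in the walls of $A$. Up to similarity, every irreducible affine reflection group arises in this way.

Let $G$ be the compact simply connected group with root system $\Phi$. Its conjugacy classes are parametrised by $\bar A=V/W$, and we consider its irreducible characters $\chi_\mu$ as functions on $V$. The heat kernel of $A$ with Dirichlet boundary conditions is
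\[
(2\pi u)^{-r/2}\sum_{w\in W}\det(w)\,e^{-|wz-\gamma|^2/2u}=e^{-\kappa u}\phi(\gamma)\phi(z)\,p_u(\gamma,z).
\]
Here $\phi$ is the normalised ground state, $\kappa=2\pi^2|\bar\rho|^2$, and
\[
p_u(\gamma,z)=\sum_\mu e^{-2\pi^2u(|\mu+\bar\rho|^2-|\bar\rho|^2)}\chi_\mu(\gamma)\overline{\chi_\mu(z)}.
\]
The function $p_u$ is an average of the heat kernel of $G$. It is thus smooth and positive on $V\times V$. It is entire in $\gamma$, and $p_u(\gamma,z)=1+O(e^{-cu})$ as $u\to\infty$, uniformly for $z\in V$ and bounded complex $\gamma$.

We denote by $Z$ the diffusion started from the class of $\gamma\in V$ in $\bar A$, with transition kernel $p_u(z,z')\phi(z')^2dz'$. It is the Brownian motion conditioned to stay in $A$, and also the radial part of Brownian motion on $G$. It lies in $A$ at all positive times. For $\gamma\in A$, the process $t\hat Z_{1/t}$ is the space-time Brownian motion with drift $\gamma$ conditioned to stay in $\mathcal C$ (see \cite{Def16,Def19,BD}).

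For $\gamma\in A$ and $\lambda=t\hat z\in\mathcal C$, completing the square gives
\begin{equation}\label{h}
h(\lambda):=\sum_{w\in W}\det(w)\,e^{(w\lambda-\lambda|\hat\gamma)}
=\Big(\frac{2\pi}t\Big)^{r/2}e^{t|z-\gamma|^2/2-\kappa/t}\,\phi(\gamma)\phi(z)\,p_{1/t}(\gamma,z).
\end{equation}
Thus $h>0$ on $\mathcal C$. The first expression shows that $h(t\hat z)\to1$ as $t\to\infty$ and $z\to\gamma$.

\section{Pitman transforms and string polytopes}

\subsection{Iterated transforms}

Put $N=r+1$. Let $(i_k)_{k\ge1}$ be an $N$-periodic sequence such that $i_1,\dots,i_N$ is an ordering of $I$. We call $i_k$ the colour of $k$. Let $\beta$ be a standard Brownian motion in $V$, let $\gamma\in V$, and put $B_t=t\hat\gamma+\beta_t$.

\begin{definition}\label{def}
Let $\pi_0=B$ and, for $k\ge1$,
\[
\xi_k(t)=-\inf_{s\le t}\alpha_{i_k}^\vee(\pi_{k-1}(s)),\qquad
\pi_k=\pi_{k-1}+\xi_k\alpha_{i_k},\qquad
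\sigma_k=\alpha_{i_k}^\vee(\pi_{k-1})+\xi_k .
\]
\end{definition}

Thus $\pi_k$ is the Pitman transform of $\pi_{k-1}$ for the root $\alpha_{i_k}$, and $\sigma_k\ge0$ is the L\'evy transform of its coordinate $\alpha_{i_k}^\vee(\pi_{k-1})$. We write $\xi(t)=(\xi_k(t))_{k\ge1}$.

\begin{theorem}\label{main}
There is a continuous process $X$, with $X_t$ of level $t$, which has the following properties.

$(i)$ Almost surely, for every $i\in I$, $\sigma_k$ converges to $\alpha_i^\vee(X)$ uniformly on compact subsets of $[0,\infty)$ as $k\to\infty$ with $i_k=i$.

$(ii)$ Almost surely, for all $0<s<t$, the path $\pi_n-X$ is constant on $[s,t]$ for all large $n$.

$(iii)$ The process $(u\bar X_{1/u})_{u>0}$ has the law of $Z$.

\noindent The process $X$ does not depend on the ordering of $I$.
\end{theorem}

\subsection{The law of the string data}

For a real sequence $x$ we define, when the series converges,
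\[
\ell_k(x)=\sum_{n\in k+N\N}\Big(x_n+x_{n+N}+\sum_{n<j<n+N}\alpha_{i_n}^\vee(\alpha_{i_j})\,x_j\Big).
\]
If $x$ is finitely supported, then
\begin{equation}\label{ell}
\ell_k(x)=x_k+\sum_{j>k}\alpha_{i_k}^\vee(\alpha_{i_j})\,x_j .
\end{equation}
We define $T(x)$, modulo $\delta$, by the equations
\[
\ell_k(x)=x_k+\alpha_{i_k}^\vee\Big(T(x)-\sum_{j\le k}x_j\alpha_{i_j}\Big),\qquad 1\le k\le N.
\]
For finitely supported $x$ we have $T(x)=\sum_j x_j\alpha_{i_j}$. For $\lambda\in\mathcal C$ we put
\[
\Gamma(\lambda)=\{x:\ \ell_k(x)\le\alpha_{i_k}^\vee(\lambda)\text{ for all }k\}.
\]
These are the inequalities which cut the string polytope of $\lambda$ out of the string cone.

\begin{theorem}\label{string}
Suppose that $\gamma\in A$.

$(i)$ The limits $\xi_k(\infty)$ are finite, and $\xi(\infty)$ is independent of $X$. Let $Q$ be its law. The series $\ell_k$ converge $Q$-almost surely, and $Q(\Gamma(\lambda))=h(\lambda)$ for all $\lambda\in\mathcal C$.

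$(ii)$ For $t>0$, the conditional law of $\xi(t)$ given $(X_s)_{s\le t}$ is $Q(\,\cdot\mid\Gamma(X_t))$, and $B_t=X_t-T(\xi(t))$.

$(iii)$ The path $(B_s)_{s\le t}$ is a measurable function of $(X_s)_{s\le t}$ and $\xi(t)$.
\end{theorem}

The proof shows that $Q$ is the scaling limit of the exponentially weighted counting measure on the integer points of the string cone. We give three applications.

\medskip
\noindent{\bf The interval.} We have $\sigma_k=\alpha_{i_k}^\vee((\pi_{k-1}+\pi_k)/2)$. For $r=1$ a weight is determined by its level and one coordinate. Thus $(\pi_{k-1}+\pi_k)/2\to X$, which is the theorem of \cite{BD}.

\medskip
\noindent{\bf Brownian motion on a compact group.} For $\gamma=0$, Theorem \ref{main} constructs the radial part of Brownian motion on $G$, started from the identity, out of $r$ real Brownian motions. For $G=SU(n)$ we have $V=\{x\in\R^n:\sum x_j=0\}$. The transform of colour $i\ne0$ adds $\sup_{s\le t}(x_{i+1}(s)-x_i(s))$ to $x_i(t)$ and subtracts it from $x_{i+1}(t)$. The transform of colour $0$ adds $\sup_{s\le t}(x_1(s)-x_n(s)-s)$ to $x_n(t)$ and subtracts it from $x_1(t)$. The exponentials $\exp(2\pi\mathrm i\,u\bar X_{1/u,j})$ are then distributed as the eigenvalues of Brownian motion on $SU(n)$.

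\medskip
\noindent{\bf Orbit measures of loop groups.} The following is an affine version of Heckman's theorem. The Laplace transform that occurs in it is Frenkel's orbital integral for the loop group of $G$ \cite{Frenkel,Def19}. What is new is the description of the measure as a projection from a string polytope.

\begin{corollary}\label{cor}
Let $\gamma\in A$. Let $\lambda_m$ be dominant integral weights such that $\lambda_m/m\to\lambda=t\hat z\in\mathcal C$ modulo $\delta$. Choose a weight $\mu$ of the irreducible module with highest weight $\lambda_m$, with probability proportional to its multiplicity times $e^{(\mu|\hat\gamma)/m}$. Then the law of $\bar\mu/m$ converges to the image of $Q(\,\cdot\mid\Gamma(\lambda))$ by $x\mapsto\bar\lambda-\overline{T(x)}$. For $\gamma+v\in A$, the Laplace transform of this limit at $v$ is
\[
e^{t(|\gamma+v|^2-|\gamma|^2)/2}\;p_{1/t}(\gamma+v,z)\big/p_{1/t}(\gamma,z).
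\]
\end{corollary}

The remaining sections contain the proofs. Unless otherwise indicated, the constants $c,C>0$ depend only on $\Phi$, $\gamma$ and the ordering of $I$.

\section{Strings}

Let $U$ be the enveloping algebra of the negative nilpotent subalgebra, with generators $F_i$, and let $\B(\infty)$ be its crystal. We denote the crystal structure by $e_i,f_i,\varepsilon_i,\wt$, and its conjugate under Kashiwara's involution by $e_i^*,f_i^*,\varepsilon_i^*$. For $b\in\B(\infty)$ put
\[
b_0=b,\qquad x_k=\varepsilon_{i_k}(b_{k-1}),\qquad b_k=e_{i_k}^{x_k}b_{k-1}.
\]
The sequence $x=x(b)$ is finitely supported and determines $b$, and $\wt b=-\sum_kx_k\alpha_{i_k}$. We call such a sequence a \emph{string} and identify it with $b$. We use three known facts.

\smallskip
(F1) \cite{Kas93b}, \cite[Section 2]{NZ}. We have $\varepsilon_i^*(x)=\max\{\ell_k(x):i_k=i\}$. The operator $f_i^*$ adds $1$ to $x_k$ at the smallest index $k$ of colour $i$ that attains this maximum. If the maximum is positive, $e_i^*$ subtracts $1$ at the largest such index. The same rule applies to $b_n$ and its string $(x_k)_{k>n}$. Moreover $f_i^*$ is a bijection from $\B(\infty)$ onto $\{\varepsilon_i^*\ge1\}$ which raises $\varepsilon_i^*$ by one, and likewise for $f_i$ and $\varepsilon_i$.

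(F2) \cite{Kas95}. For $\lambda$ dominant integral, the crystal $\B(\lambda)$ of the irreducible module $V_\lambda$ is the subset $\{b:\varepsilon_i^*(b)\le\alpha_i^\vee(\lambda)\text{ for all }i\}$ of $\B(\infty)$. It has the same $e_i$ and $\varepsilon_i$, and its weights are shifted by $\lambda$.

(F3) \cite{Kas93a,Kas93b}. On the graded dual $U^*$, let $E_i$ and $E_i^*$ be the transposes of left and right multiplication by $F_i$. The upper global basis $(G(b))_{b\in\B(\infty)}$ of $U^*$ satisfies
\[
E_iG(b)\in\varepsilon_i(b)\,G(e_ib)+\operatorname{span}\{G(b'):\varepsilon_i(b')<\varepsilon_i(b)-1\},
\]
and the same holds with $E_i^*,\varepsilon_i^*,e_i^*$.

\smallskip
For $y\in\N^n$ put $E^y=E_{i_n}^{y_n}\cdots E_{i_1}^{y_1}/(y_1!\cdots y_n!)$. We order $\N^n$ lexicographically, as in \cite{BZ}, and write $x_{\le n}=(x_1,\dots,x_n)$. By (F3),
\begin{equation}\label{lex}
E^yG(b)=G(b_n)\quad\text{if }y=x(b)_{\le n},\qquad E^yG(b)=0\quad\text{if }y>x(b)_{\le n}.
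\end{equation}

The first lemma says that $e_i^*$ may be applied to the end of a string alone, and $f_i^*$ to its beginning alone. Similar moves appear in \cite{NZ} under a positivity assumption on the sequence $(i_k)$, which we do not need. We write $\mathbf 1_k$ for the $k$th unit sequence.

\begin{lemma}\label{moves}
Let $x$ be a string, $n\ge0$ and $i\in I$.

$(a)$ Suppose that $\max\{\ell_k(x):k>n,\ i_k=i\}>0$, and let $k$ be the largest index attaining this maximum. Then $x-\mathbf 1_k$ is a string.

$(b)$ The sequence $(x_1,\dots,x_n,0,0,\dots)$ is a string.

$(c)$ Suppose that $n\ge N$, and let $k$ be the smallest index attaining $\max\{\ell_k(x):k\le n,\ i_k=i\}$. Then $x+\mathbf 1_k$ is a string.
\end{lemma}

\begin{proof}
Let $\mathcal F\subset U^*$ be the common kernel of the $E^y$ with $y>x_{\le n}$. By \eqref{lex} it contains every $G(b)$ with $x(b)_{\le n}\le x_{\le n}$. These elements span $\mathcal F$. Indeed, if $y$ is the largest value of $x(b)_{\le n}$ on the support of a nonzero vector, then $E^y$ does not annihilate that vector, because $b$ is determined by $x(b)_{\le n}$ and $b_n$. It follows that $E^{x_{\le n}}\mathcal F$ has the basis $G(b')$, $b'\in\mathcal S$, where
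\[
\mathcal S=\{b_n:\ x(b)_{\le n}=x_{\le n}\}.
\]
Left and right multiplications commute, so this space is stable under $E_i^*$. If $\varepsilon_i^*(b')>0$, the coefficient of $G(e_i^*b')$ in $E_i^*G(b')$ is nonzero. Hence $\mathcal S$ is closed under $e_i^*$. By (F1) this is $(a)$. Applying the operators $e_i^*$ repeatedly, we see that $\mathcal S$ contains the highest element of $\B(\infty)$, which is $(b)$.

For $(c)$, apply $f_i^*$ repeatedly to $x$. Each time it acts at an index larger than $n$, it replaces $b_n$ by $f_i^*b_n$. This raises the maximum of $\ell$ over the indices $>n$ of colour $i$ by $1$, and raises $\ell$ at every index $\le n$ of colour $i$ by $2$. So after a finite number $q$ of such steps, $f_i^*$ acts at an index $\le n$, and this index is $k$. Applying $(a)$ $q$ times restores $b_n$ and leaves $x+\mathbf 1_k$.
\end{proof}

Let $J_p=\{(p-1)N+1,\dots,pN\}$ be the $p$th period. For any sequence $x$ put
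\[
\Delta_p(x)=\sum_{k\in J_p}a_{i_k}\Big(x_k+\sum_{j\in J_p,\ j>k}\alpha_{i_k}^\vee(\alpha_{i_j})\,x_j\Big).
\]
By \eqref{level}, \eqref{ell} and Definition \ref{def}, we have for finitely supported $x$ and for $t\ge0$
\begin{equation}\label{delta}
\sum_{k\in J_p}a_{i_k}\ell_k(x)=\Delta_p(x),\qquad
\sum_{k\in J_p}a_{i_k}\sigma_k(t)=t-\Delta_p(\xi(t)).
\end{equation}
Moreover $\Delta_p(x)=f(\sum_{k\in J_p}x_k\alpha_{i_k})$ for a linear form $f$ on the span of the roots which does not depend on $p$. Write $\delta=\sum d_i\alpha_i$. Then $a_i\alpha_i^\vee=d_i(\alpha_i|\cdot)$, which gives $f(\delta)=\frac12(\delta|\delta)=0$. Hence $|f(\nu)|\le C|\bar\nu|$.

Part $(b)$ of the next lemma replaces the inequalities $kx_{k+1}\le(k+1)x_k$ which define the string cone of $A_1^{(1)}$ \cite{NZ}.

\begin{lemma}\label{growth}
Every string $x$ satisfies
\[
(a)\quad x_k\le Ck\max_i\varepsilon_i(x),\qquad\qquad
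(b)\quad \Delta_p(x)\ge-\frac Cp\max_{k\in J_p}x_k .
\]
\end{lemma}

\begin{proof}
$(a)$ Let $x=x(b)$. We may assume that $\omega=\max_i\varepsilon_i(b)>0$. Choose $\lambda$ with $\alpha_i^\vee(\lambda)=\varepsilon_i(b)$ for all $i$. By (F3), $G(b)$ vanishes on $\sum_iF_i^{\varepsilon_i(b)+1}U$. By \eqref{lex}, the product $F_{i_1}^{x_1}\cdots F_{i_k}^{x_k}$ is therefore not in this right ideal. Reversing all products, we see that $F_{i_k}^{x_k}\cdots F_{i_1}^{x_1}$ is nonzero in $V_\lambda=U/\sum_iUF_i^{\varepsilon_i(b)+1}$. So $\mu_k=\lambda-\sum_{j\le k}x_j\alpha_{i_j}$ is a weight of $V_\lambda$, and $(\mu_k|\mu_k)\le(\lambda|\lambda)$ by \cite[Proposition 11.4]{Kac}.

With $s_k=\omega+x_1+\dots+x_k$, this gives $|\bar\mu_k|^2\le C\omega s_k$. Hence
\[
s_k-s_{k-1}=x_k\le C|\bar\mu_k-\bar\mu_{k-1}|\le C\sqrt{\omega s_k}.
\]
So $\sqrt{s_k}-\sqrt{s_{k-1}}\le C\sqrt\omega$, and $(a)$ follows.

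$(b)$ We construct $x'\ge0$, supported in $\{1,\dots,pN\}$ and equal to $x$ on $J_p$, such that
\begin{equation}\label{mono}
\ell_k(x')\le\ell_{k+N}(x')\qquad\text{for }k\le(p-1)N .
\end{equation}
The difference $\ell_k-\ell_{k+N}$ involves only the coordinates $k,\dots,k+N$. We proceed by decreasing induction on $k$, assuming that
\[
(x_1,\dots,x_k,x'_{k+1},\dots,x'_{k+N},0,0,\dots)
\]
is a string. For $k=(p-1)N$ this is Lemma \ref{moves}$(b)$. For this string $\ell_{k+N}=x'_{k+N}\ge0$, and $\ell_j=0$ for $j>k+N$. As long as $\ell_k>\ell_{k+N}$, Lemma \ref{moves}$(a)$ with $n=k-1$ allows us to lower the $k$th coordinate by one. Let $x'_k$ be its final value. It is nonnegative because it is a coordinate of a string. We then erase the coordinate $k+N$ by Lemma \ref{moves}$(b)$, which gives the hypothesis for $k-1$.

Suppose now that $\Delta_p(x)=-d<0$. Choose $\lambda$ with $\alpha_{i_k}^\vee(\lambda)=\ell_k(x')$ for $k\in J_p$. Its level is $-d$, and $|\bar\lambda|\le C\max_{J_p}x_k$. By \eqref{mono}, $\ell_k(x')\le\alpha_{i_k}^\vee(\lambda)$ for all $k\le pN$. Put $\nu=\sum_kx'_k\alpha_{i_k}$. Its coefficient on $\alpha_0$ is nonnegative and $\lambda$ has negative level, so
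\[
\tfrac12|\bar\nu|^2=\tfrac12(\nu|\nu)=\sum_k\tfrac12(\alpha_{i_k}|\alpha_{i_k})\,x'_k\,\ell_k(x')\le(\nu|\lambda)\le(\bar\nu|\bar\lambda).
\]
Thus $|\bar\nu|\le2|\bar\lambda|$. On the other hand $\Delta_q(x')\le-d$ for every $q\le p$, so $f(\nu)\le-pd$. Therefore $pd\le C|\bar\nu|\le C\max_{J_p}x_k$.
\end{proof}

\section{Approximation by Littelmann paths}

From now on $\gamma\in A$, except at the end of the proof of Theorem \ref{main}. Put $c_i=(\hat\gamma|\alpha_i)>0$. For $m\ge1$, let $Q_m$ be the probability measure on $\B(\infty)$ proportional to $e^{(\wt b|\hat\gamma)/m}$. By (F1), (F2) and the Weyl--Kac formula,
\begin{equation}\label{geom}
Q_m(\varepsilon_i^*\ge a)=Q_m(\varepsilon_i\ge a)=e^{-ac_i/m}\quad(a\in\N),\qquad
Q_m(\B(\lambda))=h\Big(\frac{\lambda+\rho}m\Big).
\end{equation}
Let $\ch_\lambda(\gamma)$ be the sum of $e^{(\mu|\hat\gamma)/m}$ over the weights $\mu$ of $V_\lambda$, counted with multiplicity. Put
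\[
R_{\gamma'}(t\hat z)=p_{1/t}(\gamma',z)/p_{1/t}(\gamma,z).
\]
If $\lambda$ has level $n$, the Weyl--Kac formula and \eqref{h} give
\begin{equation}\label{ratio}
\frac{\ch_\lambda(\gamma')}{\ch_\lambda(\gamma)}
=e^{n((\gamma'|\gamma')-(\gamma|\gamma))/2m}\;\frac{R_{\gamma'}((\lambda+\rho)/m)}{R_{\gamma'}(\rho/m)} .
\end{equation}
This holds for $\gamma'\in A$ and, by analytic continuation, for complex $\gamma'$ near $\gamma$ when $m$ is large. Both $R_{\gamma'}(\rho/m)$ and $R_{\gamma'}((\Lambda_0+\rho)/m)$ are $1+O(e^{-cm})$.

We use the path model in the following form \cite{Lit,Jos,Kas96,BBO05}. The crystal $\B(\Lambda_0)$ is a set of paths $\eta$ on $[0,1]$, with $\eta(s)$ of level $s$. The concatenations of $n$ such paths form a disjoint union of crystals $\B(\lambda)$. Each component contains exactly one path in the closed chamber, and this path ends at $\lambda$. On these paths $\varepsilon_i=-\inf\alpha_i^\vee$, and $e_i^{\varepsilon_i}$ is the Pitman transform for $\alpha_i$.

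As in \cite{LLP,Def16}, let $\eta_1,\eta_2,\dots$ be independent elements of $\B(\Lambda_0)$ with law proportional to $e^{(\eta(1)|\hat\gamma)/m}$, and let $\Pi$ be their concatenation. Let $\Pi_n^+$ be the dominant path in the component of $\Pi|_{[0,n]}$, and let $H_n$ be its endpoint. Since Pitman transforms do not look into the future, $\Pi_n^+$ extends $\Pi_{n-1}^+$. For $t>0$ and $n=\lfloor mt\rfloor$, let $b^m_t\in\B(H_n)\subset\B(\infty)$ be the element corresponding to $\Pi|_{[0,n]}$, and put
\[
B^m_t=\Pi(mt)/m,\qquad X^m_t=(H_n+\rho)/m .
\]
The probability of a path depends only on its endpoint. Therefore
\begin{equation}\label{cond}
\text{given }\Pi_n^+,\text{ the law of }b^m_t\text{ is }Q_m(\,\cdot\mid\B(H_n)).
\end{equation}
Let $\xi_k^m$ and $\sigma_k^m$ be obtained from $B^m$ as in Definition \ref{def}. By \eqref{ell},
\begin{equation}\label{dict}
x_k(b^m_t)=m\,\xi^m_k(n/m),\qquad \ell_k(b^m_t)=\alpha_{i_k}^\vee(H_n)-m\,\sigma^m_k(n/m).
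\end{equation}

\begin{proposition}\label{approx}
As $m\to\infty$:

$(a)$ $B^m$ converges in law to $B$, for the topology of locally uniform convergence;

$(b)$ the finite dimensional distributions of $X^m$ converge to those of $(t\hat Z_{1/t})_{t>0}$.

\noindent Moreover, almost surely, for all $0<s<t$ and $p\ge1$,
\begin{equation}\label{apriori}
\sum_k\big(\xi_k(t)-\xi_k(s)\big)<\infty,\qquad
\frac{\xi_k(t)}k\to0,\qquad
\Delta_p(\xi(t))\ge-\frac Cp\max_{k\in J_p}\xi_k(t).
\end{equation}
\end{proposition}

\begin{proof}
$(a)$ Apply \eqref{ratio} with $\lambda=\Lambda_0$, and then Cauchy's estimates. Each cumulant of $\overline{\eta_1(1)}/m$ is seen to agree, up to $O(e^{-cm})$, with that of a Gaussian vector of mean $\gamma/m$ and covariance $\mathrm{Id}/m$. The invariance principle then applies to the values of $B^m$ at the multiples of $1/m$.

It remains to control $B^m$ between these times. By \eqref{level}, $\sup_s|\overline{\eta(s)}|\le C(1+\max_i\varepsilon_i(\eta))$. Consider the chain $\eta,f_i\eta,\dots,f_i^L\eta$ of the crystal which contains $\eta_1$, taken of maximal length. The probabilities decrease along this chain. So, given the chain, $\alpha_i^\vee(\eta_1(1))\ge L/2$ with probability at least $1/4$. Hence
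\[
\E\,\varepsilon_i(\eta_1)^4\le\E L^4\le64\,\E\,\alpha_i^\vee(\eta_1(1))^4\le Cm^2 .
\]
By a union bound, $\max_{j\le mt+1}\varepsilon_i(\eta_j)/m\to0$ in probability.

$(b)$ For $\gamma'\in A$, the likelihood ratio of $\Pi_n^+$ for the parameters $\gamma'$ and $\gamma$ is
\[
\frac{\ch_{H_n}(\gamma')}{\ch_{H_n}(\gamma)}\Big(\frac{\ch_{\Lambda_0}(\gamma)}{\ch_{\Lambda_0}(\gamma')}\Big)^n .
\]
This is a martingale of mean one in the filtration of the $\Pi_n^+$. By \eqref{ratio}, at $n=\lfloor mt\rfloor$ it equals $R_{\gamma'}(X^m_t)(1+o(1))$. The variables $X^m_t$ are bounded, and $R_{\gamma'}$ is continuous up to the walls. Hence, for every limit point $(X_{t_1},\dots,X_{t_j})$ with $t_1<\dots<t_j$, the sequence $R_{\gamma'}(X_{t_l})$ is a martingale of mean one in the filtration of $X$.

For fixed $t$, the functions $z\mapsto R_{\gamma'}(t\hat z)$, $\gamma'\in A$, span a dense subspace of $C(\bar A)$. Indeed, if a signed measure $\nu$ annihilates them, then $\nu/p_{1/t}(\gamma,\cdot)$ annihilates every character of $G$. The martingale property therefore determines the law of $X_{t_1}$ and the successive conditional laws. The process $t\hat Z_{1/t}$ has this martingale property, by the Markov property of $Z$ and the Chapman--Kolmogorov equation. This proves $(b)$.

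We turn to \eqref{apriori}. Each $\xi_k$ is a continuous functional of the path. So $(a)$, \eqref{dict} and Lemma \ref{growth} give the last assertion, together with
\begin{equation}\label{lin}
\xi_k(s)\le Ck\max_i\sup_{u\le s}\big(-\alpha_i^\vee(B_u)\big).
\end{equation}
They are obtained first at rational times, and then at all times by continuity.

Put $D(b)=\sum_kc_{i_k}x_k(b)/m$. The Weyl--Kac formula gives, for $\tau>0$,
\[
\sum_{b\in\B(\lambda)}e^{-\tau D(b)}=h\big(\tau(\lambda+\rho)/m\big)\sum_{b\in\B(\infty)}e^{-\tau D(b)} .
\]
Take logarithmic derivatives at $\tau=1$ and use \eqref{cond}. We get
\[
\E D(b^m_t)=\E_{Q_m}D-\E g(X^m_t),\qquad g(\lambda)=\frac d{d\tau}\log h(\tau\lambda)\Big|_{\tau=1}.
\]
By \eqref{h}, $g(t\hat z)$ is bounded for $z\in A$ and $t$ in a compact subset of $(0,\infty)$. So $\E[D(b^m_t)-D(b^m_s)]$ is bounded as $m\to\infty$. The $\xi^m_k$ are nondecreasing, so Fatou's lemma gives the first assertion of \eqref{apriori}.

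In particular $\limsup_k\xi_k(t)/k=\limsup_k\xi_k(s)/k$ for all $0<s<t$. Letting $s\to0$ in \eqref{lin} gives the second assertion.
\end{proof}

\section{Proofs of the theorems}

We first study the scaling limit of $Q_m$. Under $Q_m$, the variables $x_k/m$, $\ell_k/m$ and $\varepsilon_i^*/m$ are tight. For $\varepsilon_i^*$ and $x_k$ this follows from \eqref{geom} and Lemma \ref{growth}$(a)$. For $\ell_k$ it then follows from $\ell_k\le\varepsilon_{i_k}^*$ and \eqref{delta}. Consider a subsequence along which all these variables converge jointly in law, and denote the limits by $x_k$, $L_k$ and $Y_i$. Then $Y_i$ is exponential with parameter $c_i$, and
\[
L_k\le Y_{i_k},\qquad\sum_{k\in J_p}a_{i_k}L_k=\Delta_p(x).
\]

\begin{proposition}\label{key}
The sequence $x$ has the law of $\xi(\infty)$. Almost surely
\[
L_k\to0,\qquad L_k=\ell_k(x),\qquad Y_i=\sup\{L_k:i_k=i\}.
\]
In particular the limit does not depend on the subsequence.
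\end{proposition}

\begin{proof}
By \eqref{cond} and \eqref{geom}, the total variation distance between $Q_m$ and the law of $b^m_t$ is at most $\E[1-h(X^m_t)]$. By Proposition \ref{approx}, the distance between the laws of $x$ and $\xi(t)$ is then at most $\E[1-h(t\hat Z_{1/t})]$. This tends to $0$ as $t\to\infty$. Hence $x$ has the law of $\xi(\infty)$. By \eqref{apriori} we also get, almost surely,
\begin{equation}\label{liminf}
\liminf_p\sum_{k\in J_p}a_{i_k}L_k\ge0 .
\end{equation}
Let $S_i$ and $T_i$ be the supremum and the upper limit of $L_k$ over the indices of colour $i$. Then $T_i\le S_i\le Y_i$. By \eqref{liminf}, the $T_i$ are finite and
\begin{equation}\label{sumT}
\sum_ia_iT_i\ge0 .
\end{equation}

Fix $i$ and $n\ge N$. For a string put $M=\max\{\ell_k:k\le n,\ i_k=i\}$. Consider the move of Lemma \ref{moves}$(c)$. It raises $\ell_k$ by $1$ at the chosen index. It raises $\ell$ by $2$ at the earlier indices of colour $i$, where $\ell$ was at most $M-1$, and does not change $\ell$ at later indices. So it raises $M$ by exactly $1$. It is injective, because the chosen index becomes the largest index $\le n$ of colour $i$ attaining the new maximum. It fixes $(x_k)_{k>n}$ and multiplies the $Q_m$-mass by $e^{-c_i/m}$.

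Iterating the move, we obtain for every integer $y$ and every integer valued function $K$ of $(x_k)_{k>n}$
\[
Q_m(M\ge y)\ \ge\ \E_{Q_m}\Big[\mathbf 1_{\{M\ge K\}}\min\big(1,e^{c_i(K-y)/m}\big)\Big].
\]
Let $\epsilon>0$ and $n'\ge n+N$, and take $K=\max\{\ell_k:n<k\le n',\ i_k=i\}-\lceil m\epsilon\rceil$. Replace $y$ by $\lfloor my\rfloor$, with $y\ge0$ real, and let $m\to\infty$ along the subsequence. This gives
\[
\PP(S_i\ge y)\ \ge\ \E\Big[\mathbf 1_{\{M_n>K_{n,n'}-\epsilon\}}\min\big(1,e^{c_i(K_{n,n'}-\epsilon-y)}\big)\Big],
\]
where $M_n$ and $K_{n,n'}$ are the maxima of $L_k$ over the indices of colour $i$ in $[1,n]$ and in $(n,n']$. As $n'\to\infty$ and then $n\to\infty$, we have $M_n\to S_i$ and $K_{n,n'}\to T_i\le S_i$. So the indicator tends to one. Letting $\epsilon\to0$, we obtain
\begin{equation}\label{compare}
e^{-c_iy}=\PP(Y_i\ge y)\ \ge\ \PP(S_i\ge y)\ \ge\ \E\min\big(1,e^{c_i(T_i-y)}\big).
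\end{equation}
Multiply by $e^{c_iy}$ and let $y\to\infty$. We get $\E e^{c_iT_i}\le1$.

On the other hand, by convexity and \eqref{sumT},
\[
\sum_i\frac{a_i}{c_i}\big(e^{c_iT_i}-1\big)\ \ge\ \sum_ia_iT_i\ \ge\ 0,
\]
and the first inequality is strict unless every $T_i$ is zero. The left side has nonpositive expectation. Hence $T_i=0$ almost surely, for every $i$.

Together with \eqref{liminf} this gives $L_k\to0$. The difference $L_k-L_{k+N}$ is the first term of the series defining $\ell_k(x)$, so $L_k=\ell_k(x)$. Finally, \eqref{compare} now shows that $S_i$ has the same law as $Y_i$. Since $S_i\le Y_i$, they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal D$ be a countable dense subset of $(0,\infty)$. Pass to a subsequence along which $(B^m,(X^m_t)_{t\in\mathcal D})$ converges in law to a pair $(B,(X_t)_{t\in\mathcal D})$. Fix $t\in\mathcal D$. By \eqref{dict}, the variables $\ell_k(b^m_t)/m$ converge, jointly with this pair, to
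\[
L_k(t)=\alpha_{i_k}^\vee(X_t)-\sigma_k(t).
\]
By \eqref{cond} and \eqref{geom}, for $\epsilon>0$ and every continuous function $\psi$ of the sequence with values in $[0,1]$, we have in the limit
\[
\E\,\psi(L(t))\le\epsilon^{-1}\E\,\psi(L)+\PP(h(X_t)\le\epsilon).
\]
The inequality extends to Borel functions $\psi$. Since $X_t\in\mathcal C$ almost surely, the law of $L(t)$ is absolutely continuous with respect to that of $L$. By Proposition \ref{key}, $L_k(t)\to0$ almost surely. In other words
\begin{equation}\label{point}
\alpha_i^\vee(X_t)=\lim_{k\to\infty,\ i_k=i}\sigma_k(t),\qquad t\in\mathcal D .
\end{equation}
Thus $X_t$ is a function of $(B_s)_{s\le t}$. The pair $(B^m,X^m)$ does not involve the ordering of $I$, so neither does this function.

Let $s\in\mathcal D$ and $t>s$. By \eqref{apriori} and the monotonicity of the $\xi_k$, the paths $\pi_k-\pi_k(s)$ converge uniformly on $[s,t]$, and $\xi_k-\xi_k(s)\to0$ uniformly on $[s,t]$. With \eqref{point}, this shows that $X$ extends to a continuous process on $(0,\infty)$, that
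\[
X-X_s=\lim_k\big(\pi_k-\pi_k(s)\big)\quad\text{on }[s,t],
\]
and that the convergence in $(i)$ is uniform on $[s,t]$. Proposition \ref{approx}$(b)$ now gives $(iii)$. In particular $X_u\in\mathcal C$ for all $u>0$, and we may put $X_0=0$.

For $u\le s$ we have $0\le\alpha_i^\vee(X_u)\le s$. For $u\le s$ and $k\in J_p$, \eqref{delta} and \eqref{apriori} give
\[
0\le\sigma_k(u)\le s+\frac Cp\max_{j\in J_p}\xi_j(s).
\]
The last term tends to $0$ as $p\to\infty$. Since $s$ can be taken arbitrarily small, $(i)$ follows.

The $\alpha_i^\vee(X)$ are positive on $[s,t]$. So, for large $k$, $\sigma_k$ does not vanish on $[s,t]$, and $\xi_k$ is constant there. This proves $(ii)$.

It remains to treat an arbitrary drift $\gamma'\in V$. By the Cameron--Martin formula, the almost sure statements remain true. Let $F$ be a bounded function of $(X_s)_{s\le t}$, and let $\E$ still refer to the drift $\gamma\in A$. For $\gamma'\in A$, assertion $(iii)$ for the two drifts and the Markov property of $Z$ give
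\[
\E\Big[F\,e^{(\gamma'-\gamma|\bar B_t)-t(|\gamma'|^2-|\gamma|^2)/2}\Big]=\E\big[F\,R_{\gamma'}(X_t)\big].
\]
Both sides are analytic in $\gamma'$, so the identity holds for all $\gamma'\in V$. It says that $(iii)$ holds for the drift $\gamma'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{string} and Corollary \ref{cor}]
By Proposition \ref{key}, $\xi(\infty)$ is finite and the series $\ell_k$ converge $Q$-almost surely. Moreover $\Gamma(\lambda)$ coincides, up to a null set, with the event that $Y_i\le\alpha_i^\vee(\lambda)$ for all $i$. The $Y_i$ have continuous laws. Hence, if $\lambda_m/m\to\lambda\in\mathcal C$, then (F2) and \eqref{geom} give
\[
Q(\Gamma(\lambda))=\lim_mQ_m(\B(\lambda_m))=h(\lambda),
\]
and the law of $(x_k/m,\ell_k/m)_k$ under $Q_m(\,\cdot\mid\B(\lambda_m))$ converges to that of $(x_k,\ell_k(x))_k$ under $Q(\,\cdot\mid\Gamma(\lambda))$.

Since $T(x)$ is a linear function of the $x_k$ and $\ell_k(x)$ with $k\le N$, this proves the convergence in Corollary \ref{cor}. The Laplace transform is the limit of \eqref{ratio}.

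We may assume that $t\in\mathcal D$. The same convergence allows us to pass to the limit in \eqref{cond}, which gives the conditional law in $(ii)$. Since $L_k(t)\to0$, we have $L_k(t)=\ell_k(\xi(t))$. For $k\le N$ this is the identity $B_t=X_t-T(\xi(t))$. As $t\to\infty$ we have $h(X_t)\to1$, so $(ii)$ implies that $\xi(\infty)$ is independent of $X$. This proves $(i)$ and $(ii)$.

For $(iii)$ we use the inversion formula for a Pitman transform,
\[
\xi_k(u)=\min\Big(\xi_k(t),\ \inf_{u\le v\le t}\alpha_{i_k}^\vee(\pi_k(v))\Big),\qquad u\le t .
\]
It holds because $\alpha_{i_k}^\vee(\pi_k)=\sigma_k+\xi_k$, and $\xi_k$ increases only when $\sigma_k=0$. It recovers $\pi_{k-1}$ on $[s,t]$ from $\pi_k$ on $[s,t]$ and $\xi_k(t)$. Apply it successively for $k=n,\dots,1$, starting from the path
\[
X-T(\xi(t))+\sum_{k\le n}\xi_k(t)\alpha_{i_k}.
\]
By $(ii)$ and Theorem \ref{main}$(ii)$, for every $s>0$ this path equals $\pi_n$ on $[s,t]$ when $n$ is large. The resulting paths therefore converge to $B$ on $(0,t]$ as $n\to\infty$.
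\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Bar} Yu. Baryshnikov, GUEs and queues, \emph{Probab. Theory Related Fields} 119 (2001).

\bibitem{BZ} A. Berenstein and A. Zelevinsky, String bases for quantum groups of type $A_r$, \emph{Adv. Soviet Math.} 16 (1993).

\bibitem{BBO05} Ph. Biane, Ph. Bougerol and N. O'Connell, Littelmann paths and Brownian paths, \emph{Duke Math. J.} 130 (2005).

\bibitem{BBO09} Ph. Biane, Ph. Bougerol and N. O'Connell, Continuous crystal and Duistermaat--Heckman measure for Coxeter groups, \emph{Adv. Math.} 221 (2009).

\bibitem{BD} Ph. Bougerol and M. Defosseux, Pitman transforms and Brownian motion in the interval viewed as an affine alcove, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 55 (2022).

\bibitem{BJ} Ph. Bougerol and Th. Jeulin, Paths in Weyl chambers and random matrices, \emph{Probab. Theory Related Fields} 124 (2002).

\bibitem{Def08} M. Defosseux, Orbit measures and interlaced determinantal point processes, \emph{C. R. Math. Acad. Sci. Paris} 346 (2008).

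\bibitem{Def16} M. Defosseux, Affine Lie algebras and conditioned space-time Brownian motions in affine Weyl chambers, \emph{Probab. Theory Related Fields} 165 (2016).

\bibitem{Def19} M. Defosseux, Kirillov--Frenkel character formula for loop groups, radial part and Brownian sheet, \emph{Ann. Probab.} 47 (2019).

\bibitem{DH} M. Defosseux and C. Herent, A converse to Pitman's theorem for a space-time Brownian motion in a type $A_1^1$ Weyl chamber, arXiv preprint.

\bibitem{Frenkel} I. B. Frenkel, Orbital theory for affine Lie algebras, \emph{Invent. Math.} 77 (1984).

\bibitem{Heckman} G. J. Heckman, Projections of orbits and asymptotic behavior of multiplicities for compact connected Lie groups, \emph{Invent. Math.} 67 (1982).

\bibitem{Jos} A. Joseph, \emph{Quantum groups and their primitive ideals}, Springer, 1995.

\bibitem{Kac} V. G. Kac, \emph{Infinite dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

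\bibitem{Kas93a} M. Kashiwara, Global crystal bases of quantum groups, \emph{Duke Math. J.} 69 (1993).

\bibitem{Kas93b} M. Kashiwara, The crystal base and Littelmann's refined Demazure character formula, \emph{Duke Math. J.} 71 (1993).

\bibitem{Kas95} M. Kashiwara, On crystal bases, in \emph{Representations of groups}, CMS Conf. Proc. 16, 1995.

\bibitem{Kas96} M. Kashiwara, Similarity of crystal bases, \emph{Contemp. Math.} 194 (1996).

\bibitem{LLP} C. Lecouvey, E. Lesigne and M. Peign\'e, Conditioned random walks from Kac--Moody root systems, \emph{Trans. Amer. Math. Soc.} 368 (2016).

\bibitem{Lit} P. Littelmann, Paths and root operators in representation theory, \emph{Ann. of Math.} 142 (1995).

\bibitem{NZ} T. Nakashima and A. Zelevinsky, Polyhedral realizations of crystal bases for quantized Kac--Moody algebras, \emph{Adv. Math.} 131 (1997).

\bibitem{OY} N. O'Connell and M. Yor, A representation for non-colliding random walks, \emph{Electron. Comm. Probab.} 7 (2002).

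\bibitem{Pitman} J. W. Pitman, One-dimensional Brownian motion and the three-dimensional Bessel process, \emph{Adv. in Appl. Probab.} 7 (1975).

\end{thebibliography}
\end{document}
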